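\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Complements for slc pairs]
{Boundedness of complements for semi log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rd}[1]{\lfloor #1\rfloor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
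\newtheorem{nota}[thm]{Notation}
\newtheorem{step}{Step}
\newtheorem{nasi}[thm]{}

\begin{document}

\begin{abstract}
We prove that complements are bounded for complex projective semi log
canonical pairs with hyperstandard coefficients in every dimension.
No positivity of the anti-log canonical divisor is assumed, and the bound
does not depend on the number of irreducible components.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

An {\em $n$-complement} of a projective pair $(X,B)$ is a $\Q$-divisor
$B^+\geq B$ such that $(X,B^+)$ is semi log canonical (slc) and
$n(K_X+B^+)$ is a linearly trivial Cartier divisor.
The boundedness problem asks whether a pair which has some complement has one
with $n$ determined by the dimension and the coefficients.
We solve this problem for varieties which need not be normal.
For a positive integer $I$, set
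$$\Phi_I:=\Big\{1-\frac{a}{Ib}\ \Big|\ a,b\in\Z,\ 0\leq a\leq I,\ b\geq 1\Big\}.$$
Every finite subset of $[0,1]\cap\Q$, and every hyperstandard set, lies in
some $\Phi_I$.

\begin{thm}\label{intro-main}
For positive integers $d$ and $I$, there is a positive integer $n=n(d,I)$
with the following property.
Let $(X,\Delta)$ be a complex projective slc pair of dimension $d$ with
$K_X+\Delta\sim_{\Q}0$, and let $B\leq\Delta$ be a $\Q$-divisor with
coefficients in $\Phi_I$.
Then $(X,B)$ has an $n$-complement.
\end{thm}

The complement can be chosen to keep all the lc places of $(X,\Delta)$ and,
if $X$ is connected, all its automorphisms (Theorem~\ref{main}).

\begin{cor}\label{intro-fano}
Let $(X,B)$ be a complex projective slc pair of dimension $d$ with
coefficients in $\Phi_I$. If $-(K_X+B)$ is semi-ample, for instance if
$(X,B)$ is an slc Fano pair, then $(X,B)$ has an $n(d,I)$-complement.
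\end{cor}

We recall what is known.
Shokurov introduced complements in \cite{Sho92}, where nodal curves are
treated, and he studied surfaces in \cite{Sho00}.
After the work \cite{PS}, Birkar \cite{Bir19} proved boundedness for
varieties of Fano type, and \cite{Sho20} deals with more general coefficients.
Shokurov conjectured that the Fano type assumption can be removed, and he
singled out the non-normal case as ``a real challenge''
\cite[Remark~3(2)]{Sho20}.
Filipazzi, Moraga and Xu \cite{FMX} removed the Fano type assumption for
normal threefolds. On the way they constructed complements on semi-dlt
surfaces which occur as boundaries of threefolds with semi-ample anti-log
canonical divisor.
The case $B=\Delta$ of Theorem~\ref{intro-main} is the slc index conjecture.
It is proved in \cite{JL} for $d\leq 3$ and in \cite{OAI-slc} in general.

Our proof depends on three results of the recent preprints \cite{OAI-LA},
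\cite{OAI-UPI} and \cite{OAI-slc}, which are stated in Theorem~\ref{input}.
For connected non-normal $X$ with $d\leq 3$, the cases we need are older
(Remark~\ref{lowdim}).

For normal $X$, one can run a minimal model program to make $-(K_X+B)$
semi-ample, as in \cite{FMX}.
This reduction is not available for non-normal $X$.
The models of the components need not fit together (cf.\ \cite{AK}), and the
anti-canonical ring need not be finitely generated.
The next example is an anti-canonical analogue of those in \cite{Kol11}.

\begin{ex}\label{nonfg}
Let $\sigma$ be the negative section of the Hirzebruch surface $\mathbb F_2$
and let $D$ be a fiber. Glue $D$ to the line $\{z=0\}\subset\PP^2$ so that
$\sigma\cap D$ goes to $\{y=z=0\}$. We get a projective simple normal
crossing surface $X$, and suitable toric boundaries of the two components
give a complement of $(X,0)$.
The restrictions of $-mK_X$ to the components are $\MO_{\PP^2}(2m)$ and
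$m(2\sigma+3D)$. Sections of the latter cut out on $D$ exactly the forms of
degree $2m$ divisible by $y^{\lceil m/2\rceil}$.
Hence $\bigoplus_m H^0(X,-mK_X)$ surjects onto the ring spanned by the
monomials $x^ay^bz^c$ of degree $2m$ with $c>0$ or $b\geq m/2$.
In this ring every $x^{2m-1}z$ is indecomposable, so neither ring is
finitely generated.
\end{ex}

We therefore never modify $X$ as a whole.
We regard each lc stratum of $(X,\Delta)$ as a function field with a
pluricanonical form, and we put a complement on all these fields at once.
These complements are compatible with residues and invariant under every
birational map which preserves the forms.
This scheme comes from the admissible sections of Fujino \cite{Fuj00}, but
two new difficulties arise.

First, the degree must stay bounded, so we cannot multiply the translates of
a section. We take an average instead.
Second, anti-pluricanonical sections are not birational invariants, and a
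section on a stratum lifts only if it vanishes at places dictated by the
larger strata. We record such requirements as {\em conditions} with
coefficients in $\Phi_I$. Conditions are passed down to smaller strata, and
sections are passed up. The process closes because a minimal stratum carries
one invariant complement of bounded index which satisfies all possible
conditions.

\begin{nasi}[Overview of contents]
Section~1 fixes the language and states the main results that we quote.
Section~2 extends complements from the boundary of a dlt model.
Section~3 constructs invariant complements on minimal strata.
Section~4 builds the compatible system and proves Theorem~\ref{intro-main}.
Section~5 contains three standard facts on dlt pairs, with proofs.
\end{nasi}

\section{Notations and quoted results}

We work over $\C$. Our terminology for pairs follows \cite{Kol13}, except
that $a(E;V,B)$ denotes the {\em log} discrepancy.
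We write $B\in\Phi_I$ if all the coefficients of $B$ lie in $\Phi_I$.
Note that $\Phi_I\cap[0,t]$ is finite for $t<1$.
The integers $d$ and $I$ are fixed throughout.

\begin{nasi}[Forms]
Let $K$ be a finitely generated field over $\C$, and let $\dim K$ be its
transcendence degree.
A {\em divisor of $K$} is a prime divisor $E$ on some normal variety with
function field $K$. We identify it with the valuation $\ord_E$.

A {\em form of degree $l$} is an element of
$(\bigwedge^{\dim K}\Omega_{K/\C})^{\otimes l}$.
The degree $l$ is always even and non-zero, and it may be negative.
For a form $\theta\neq0$ of degree $l$ and a normal variety $V$ with function
field $K$, set
$$\Delta(\theta,V):=-\frac1l\dv_V(\theta),\qquad
a(E,\theta):=1+\frac1l\ord_E(\theta).$$
Then $l(K_V+\Delta(\theta,V))\sim0$ and
$a(E,\theta)=a(E;V,\Delta(\theta,V))$.
We say that $\theta$ is {\em lc} if $\theta\neq 0$ and $a(E,\theta)\geq0$
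for all $E$.

Suppose $\ord_E(\theta)\geq -l$. In coordinates with $E=\{x=0\}$, write
$\theta=u\,(\frac{dx}{x}\wedge dy_1\wedge\cdots)^{\otimes l}$.
The {\em residue} $\theta|_E:=u|_E\,(dy_1\wedge\cdots)^{\otimes l}$ is a form
on $\C(E)$. It is non-zero if and only if $a(E,\theta)=0$.
Since $l$ is even, the iterated residue $\theta|_T$ on a stratum $T$ of a
simple normal crossing divisor does not depend on the order.

If $\theta=u\sigma^{\otimes l}$ for a top differential form $\sigma$, and
$t=(t_1,\dots,t_r)$ are variables, we define a form on $K(t)$ by
$$\theta\langle t\rangle:=
u\,\Big(\sigma\wedge\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_r}{t_r}\Big)^{\otimes l}.$$
\end{nasi}

\begin{dfn}
A {\em Calabi--Yau field} is a field $K$ as above with an lc form $\omega$ of
degree $m>0$, such that $\Delta_V:=\Delta(\omega,V)$ is effective for some
normal projective variety $V$ with function field $K$.
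Such a $V$ is called a {\em model}.
It is a {\em dlt model} if $(V,\Delta_V)$ is $\Q$-factorial and dlt.
An {\em isomorphism} of Calabi--Yau fields is a $\C$-isomorphism which
preserves the forms. We denote the automorphism group by $\Gamma_K$.

A divisor $E$ with $a(E,\omega)=0$ is an {\em lc divisor}.
Then $K_E:=(\C(E),\omega|_E)$ is a Calabi--Yau field
(Lemma~\ref{toroidal}).
We say that $K$ is {\em klt} if it has no lc divisor.
\end{dfn}

None of our bounds will depend on $m$.

\begin{dfn}
A {\em condition} on a Calabi--Yau field is a pair $(V,B)$, where $V$ is a
model, $B\in\Phi_I$ and $B\leq\Delta_V$. For even $n>0$, set
$$H_n(V,B):=\{\text{forms $s\neq 0$ of degree $-n$ with }
\dv_V(s)\geq nB\}\cup\{0\}.$$
This vector space has finite dimension.
Its elements are said to {\em satisfy} $(V,B)$.
\end{dfn}

\begin{thm}\label{input}
\begin{enumerate}
\item A projective lc pair with rational boundary and pseudo-effective log
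canonical divisor has a good log minimal model.
\item For positive integers $d$ and $J$, there is an even multiple $N(d,J)$
of $J$ such that $N(d,J)(K_F+B_F)\sim0$ for every projective lc pair
$(F,B_F)$ with $\dim F\leq d$, $B_F\in\Phi_J$ and $K_F+B_F\sim_{\Q}0$.
\item We can choose $N(d,J)$ so that, if this pair is klt, then each of its
crepant birational self-maps acts trivially on $H^0(F,N(d,J)(K_F+B_F))$.
\end{enumerate}
\end{thm}

Assertion (1) is \cite[Theorem~11.1]{OAI-LA}, and (2) is
\cite[Theorem~1.2]{OAI-UPI}.
Assertion (3) follows from (2) and the character theorem of \cite{OAI-slc}
(see Section~1.2 there), which bounds the order of the action in terms of the
dimension and the index.
The algebraic closure of a finitely generated extension of $\C$ is isomorphic
to $\C$ as a field. Thus (2) and (3) apply to geometric generic fibers.
From now on, we set
$$N:=N(d,I),\qquad N_1:=N(d,N).$$

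\begin{thm}[{\cite[Proposition~4.37 and Theorem~4.40]{Kol13}}]\label{link}
Let $g:Y\to Z$ be a projective morphism of normal varieties with
$g_*\MO_Y=\MO_Z$. Let $\theta$ be a form such that $(Y,\Theta)$ is a dlt
pair, where $\Theta:=\Delta(\theta,Y)$.
\begin{enumerate}
\item Suppose that $\rd\Theta$ is disconnected on the generic fiber $F$.
Then $\rd\Theta$ has exactly two horizontal components $S_1$ and $S_2$.
There is a $\C(Z)$-isomorphism $\C(S_1)\simeq\C(S_2)$ which takes
$\theta'|_{S_1}$ to $\theta'|_{S_2}$ for every form $\theta'$ such that
$\Delta(\theta',Y)=\Theta$ on $F$.
\item Let $z\in Z$. Let $T_1$ and $T_2$ be minimal among the lc centers which
meet $g^{-1}(z)$, and suppose $g(T_1)=g(T_2)=\overline{\{z\}}$.
Then some $k(z)$-isomorphism $\C(T_1)\simeq\C(T_2)$ takes $\theta|_{T_1}$ to
$\theta|_{T_2}$.
\end{enumerate}
\end{thm}

The isomorphisms are given by a $\PP^1$-link in (1), and by a chain of
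$\PP^1$-links inside lc centers in (2).
They preserve residues for the following reason.
On the generic fiber of a link, the boundary is $\{t=0\}+\{t=\infty\}$.
Hence the form equals $\theta_0\langle t\rangle$ for a form $\theta_0$ on the
base, and both residues are $\theta_0$.

\begin{thm}[{\cite[Theorem~1.1]{FG}}]\label{finite}
Let $(V,\Theta)$ be a projective lc pair such that $K_V+\Theta$ is
semi-ample and $l(K_V+\Theta)$ is Cartier. Then the crepant birational
self-maps of $(V,\Theta)$ act on $H^0(V,l(K_V+\Theta))$ through a finite
group.
\end{thm}

\begin{thm}[{\cite[Theorem~1.10]{Bir19}}]\label{birkar}
For positive integers $d$ and $J$, there is a positive integer $n$ with the
following property.
Let $(Z,B+M)$ be a projective generalized klt pair with $\dim Z\leq d$.
Suppose that $B\in\Phi_J$, that $J$ times the nef part is b-Cartier, and that
$-(K_Z+B+M)$ is ample.
Then there is a $\Q$-divisor $D\geq0$ such that $(Z,B+D+M)$ is generalized lc
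and $n(K_Z+B+D+M)\sim0$.
\end{thm}

Here $Z$ is of Fano type by \cite[2.13]{Bir19}, as the cited theorem requires.

\section{Boundaries of dlt models}

In this section, we compare forms of negative degree on a dlt model with
their residues on the reduced boundary.
The main result is Proposition~\ref{extension}.
We begin by showing that the boundary detects log canonicity.

\begin{lem}\label{lc-criterion}
Let $V$ be a dlt model of a Calabi--Yau field, and suppose
$S:=\rd{\Delta_V}\neq0$. Let $s\in H_n(V,S)$.
If $s|_{S_i}$ is lc for every component $S_i$ of $S$, then $s$ is lc.
\end{lem}

\begin{proof}
The effective divisor $D:=\Delta(s,V)$ has coefficient one along $S_i$, and
its different on $S_i$ is $\Delta(s|_{S_i},S_i)$.
By inversion of adjunction \cite{Kaw}, $(V,D)$ is lc on an open neighborhood
$V^\circ$ of $S$.

Suppose that $(V,D)$ is not lc. Take a rational $t<1$ so close to $1$ that
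$(V,D_t)$ is not lc, where $D_t:=(1-t)\Delta_V+tD$.
On $V^\circ$ this pair is lc, and its lc places there are lc places of
$(V,\Delta_V)$. Hence its non-klt locus meets $V^\circ$ exactly in $S$, and
it also has a point outside $V^\circ$. So this locus is disconnected.
However, a projective pair with effective $D_t$ and $K_V+D_t\sim_{\Q}0$ which
is not lc has connected non-klt locus
(\cite[Theorem~6.3]{Amb03}, see also \cite[Theorem~1.2]{Bir24}).
This is a contradiction.
\end{proof}

The divisor $L$ in the next proof is the usual one in the theory of
complements (cf.\ \cite{PS}, \cite{Bir19}).
The division into a connected case and a linked case is the one used for
pluricanonical sections in \cite{Fuj00} and \cite[Section~4]{Tan}.

\begin{prop}\label{extension}
Let $(V,B)$ be a condition on a Calabi--Yau field of dimension at most $d$.
Assume that $V$ is a dlt model, that $\rd B=\rd{\Delta_V}=:S$, and that
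$\Delta_V-B$ is semi-ample.
Write $S=\sum S_i$ and $B_i:=\Diff_{S_i}(B-S_i)$.
Let $n$ be a positive multiple of $N$, and let $s_i\in H_n(S_i,B_i)$ be forms
with the following properties.
\begin{enumerate}
\item[(a)] $s_i|_T=s_j|_T$ for every component $T$ of $S_i\cap S_j$, where
$i\neq j$.
\item[(b)] Every isomorphism $K_{S_i}\simeq K_{S_j}$ takes $s_i$ to $s_j$.
Here $i=j$ is allowed.
\end{enumerate}
Then there is $s\in H_n(V,B)$ such that $s|_{S_i}=s_i$ for all $i$.
\end{prop}

Note that $(S_i,B_i)$ is a condition on $K_{S_i}$ by Lemma~\ref{coeff}(2).

\begin{proof}
Let $f:V\to Z$ be the contraction defined by $\Delta_V-B$.
Then $\Delta_V-B$ is vertical, and $-(K_V+B)\sim_{\Q}f^*A$ with $A$ ample.
Take a log resolution $h:Y\to V$ of $(V,\Delta_V)$ which is an isomorphism
over the generic points of the lc centers. Set $g:=f\circ h$ and write
$$K_Y+S_Y+C=h^*(K_V+B),$$
where $S_Y=\sum S_{Y,i}$ is the strict transform of $S$.
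The coefficients of $C$ are less than one. Set
$$L:=-nK_Y-nS_Y-\rd{(n+1)C}.$$
A section of $L$ is a form $s$ of degree $-n$ with
$\dv_Y(s)\geq nS_Y+\rd{(n+1)C}$.
By Lemma~\ref{coeff}(1), we have $H^0(Y,L)\subset H_n(V,B)$.

\setcounter{step}{0}
\begin{step}
We show that the $s_i$ define a section $t\in H^0(S_Y,L|_{S_Y})$.

The divisor $\frac1n\dv(s_i)-B_i$ is effective and $\Q$-Cartier if
$s_i\neq0$. Pulling it back to $S_{Y,i}$, we obtain
$$\dv_{S_{Y,i}}(s_i)\geq n(S_Y-S_{Y,i}+C)|_{S_{Y,i}}.$$
If an integer $q$ satisfies $q\geq nc$ with $c<1$, then $(n+1)c<q+1$, so
$q\geq\rd{(n+1)c}$. Since $S_Y+C$ has simple normal crossing support, it
follows that $s_i$ is a section of $L|_{S_{Y,i}}$.
By (a), these sections agree on the double intersections of $S_Y$.
Hence they glue.
\end{step}

\begin{step}
We show that it is enough to extend $t$ over the generic point $\xi$ of $Z$.

We have
$$L-S_Y\sim_{\Q}K_Y+\{(n+1)C\}+(n+1)g^*A.$$
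By Koll\'ar's vanishing and torsion-freeness theorems
(see \cite[Theorem~6.3]{Fuj11}), $H^1(Z,g_*\MO_Y(L-S_Y))=0$ and
$R^1g_*\MO_Y(L-S_Y)$ is torsion-free.
By the Leray spectral sequence, the restriction
$$H^1(Y,L-S_Y)\to H^1(Y_\xi,L-S_Y)$$
is injective. The obstruction to extending $t$ lies in the left-hand group,
so the claim follows. In particular, we may assume that some $S_i$ is
horizontal.
\end{step}

\begin{step}
We extend $t$ over $\xi$.

Let $k:=\C(Z)$ and let $F$ be the generic fiber of $f$. We have $B=\Delta_V$
on $F$. By Theorem~\ref{input}(2), $n(K_F+B|_F)$ is trivial over $\bar k$,
hence over $k$. So there is a form $u$ of degree $-n$ with $\dv(u)=nB$ on
$F$. It is a section of $L$ on $Y_\xi$.
For horizontal $S_i$, the function
$$c_i:=s_i/(u|_{S_i})$$
is regular on $S_i\cap F$. Thus it lies in the finite extension
$k_i:=H^0(S_i\cap F,\MO)$ of $k$.
It suffices to show that all the $c_i$ are equal to one element $c\in k$,
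because then $cu$ extends $t$.

The irreducible components of $(S\cap F)_{\bar k}$ correspond to the pairs
$(i,\iota)$, where $\iota:k_i\to\bar k$ is a $k$-embedding.
Attach the value $\iota(c_i)$ to such a component.
Since $S_i$ is normal, two distinct components which meet have different
indices $i$. By (a), they have the same value.
Therefore we are done if $(S\cap F)_{\bar k}$ is connected.

Suppose that it is disconnected. Applying Theorem~\ref{link}(1) after a large
finite extension of $k$, we get $\sum[k_i:k]=2$. There are two cases.

Assume that $S_1$ and $S_2$ are horizontal and $k_1=k_2=k$.
Theorem~\ref{link}(1) gives a $k$-isomorphism $\C(S_1)\simeq\C(S_2)$ which
preserves the residues of both $\omega$ and $u$. By (b), it takes $c_1$ to
$c_2$. Hence $c_1=c_2$.

Assume that only $S_1$ is horizontal and $[k_1:k]=2$.
Then $(S_1\cap F)\otimes_kk_1$ consists of two copies of $S_1\cap F$ with
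conjugate $k_1$-structures. Apply Theorem~\ref{link}(1) over $k_1$.
We get an automorphism of $\C(S_1)$ which preserves the residues of $\omega$
and $u$, and which induces the non-trivial $k$-automorphism of $k_1$.
By (b), it fixes $c_1$. Hence $c_1\in k$.
\qedhere
\end{step}
\end{proof}

\section{Invariant complements on klt fields}

In this section, $(K,\omega)$ is a klt Calabi--Yau field of dimension at most
$d$, and $\Gamma:=\Gamma_K$. The main result is Theorem~\ref{klt}.
The group $\Gamma$ may be infinite, so we cannot divide a model by it.
We divide the base of a fibration instead.

\begin{nota}\label{nota-klt}
By \cite[Corollary~1.4.3]{BCHM}, there is a $\Q$-factorial model $V$ whose
prime divisors are exactly the divisors $E$ of $K$ with $a(E,\omega)\leq1$.
Define $B$ by lowering each coefficient of $\Delta_V$ to the largest element
of $\Phi_I$ not exceeding it. This is the lower approximation used in
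\cite{Sho20}.
The space $H_n(V,B)$ is $\Gamma$-stable, and its elements satisfy every
condition on $K$.

Let $V\dashrightarrow W$ be given by Lemma~\ref{mmp}(2), and let $f:W\to Z$
be the contraction defined by $\Delta_W-B_W$. Set $k:=\C(Z)$ and let $F$ be
the generic fiber. Since $Z=\Proj\bigoplus_{m\mid n}H_n(V,B)$, the group
$\Gamma$ preserves $k$ and acts on $Z$. Let $H\subset\Aut(Z)$ be its image.
\end{nota}

\begin{lem}\label{eta}
The group $H$ is finite. Set $Z_0:=Z/H$ and let $f_0:W\to Z_0$ be the induced
morphism. There are a $\Gamma$-invariant form $\eta$ of degree $N$ and an
ample $\Q$-divisor $L$ on $Z_0$ such that
$$a(E;W,B_W)=a(E,\eta)+\ord_E(f_0^*L)$$
for every divisor $E$ of $K$.
\end{lem}

\begin{proof}
The invariant sections $\omega^{-n/m}\in H_n(V,B)$ define an $H$-invariant
ample $\Q$-divisor $A$ on $Z$ with $f^*A=\Delta_W-B_W$.
Hence $\Gamma$ acts by crepant birational maps on
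$(W,\Delta_W+\epsilon f^*A)$. This pair is klt for small rational
$\epsilon>0$, and its log canonical divisor is $\Q$-linearly equivalent to
$\epsilon f^*A$. By Theorem~\ref{finite}, $H$ is finite.
Let $A_0$ be the $\Q$-divisor on $Z_0$ whose pull-back is $A$.

Consider the forms $\eta$ of degree $N$ with $\eta^m/\omega^N\in k$.
The non-zero ones are those with $\Delta(\eta,W)=B_W$ on $F$.
By Theorem~\ref{input}(2), they form a one-dimensional $k$-vector space.
The group $\Gamma$ acts on it semi-linearly, and the kernel of $\Gamma\to H$
acts trivially by Theorem~\ref{input}(3).
By Hilbert's Theorem~90, there is an invariant generator $\eta$.
Then $\varphi:=\eta^m/\omega^N$ lies in $k^H=\C(Z_0)$, and
$L:=A_0-\frac1{mN}\dv(\varphi)$ has the required property.
\end{proof}

Let $P$ be a divisor of a subfield $k_0\subset K$. We say that $E$ {\em lies
over} $P$ if $\ord_E|_{k_0}=\mu_E\ord_P$ for an integer $\mu_E>0$.
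For $k_0=k^H$ or $k_0=k$, set
$$\alpha(P):=\min_{E\text{ over }P}\frac{a(E,\eta)}{\mu_E}.$$
By Lemma~\ref{eta}, $\alpha(P)+\ord_P(L)$ is the lc threshold, over the
generic point of $P$, of the pull-back of $P$ with respect to $(W,B_W)$.
In particular, the minimum exists and is rational, and
$\alpha(P)+\ord_P(L)>0$.

Let $Q$ be a divisor of $k$ over a divisor $P$ of $k^H$, with ramification
index $e$. The group $\Gamma$ fixes $\eta$ and permutes such $Q$
transitively. Therefore
\begin{equation}\label{ram}
\alpha(Q)=e\,\alpha(P).
\end{equation}

The next lemma bounds the denominators of $\alpha$ independently of $H$.
Without the group, bounded denominators for the moduli part are proved in
\cite[Proposition~4.1]{OAI-UPI}.
Characters are transported along $\PP^1$-links in a similar way in
\cite{OAI-slc}.

\begin{lem}\label{denominator}
We have $N_1\alpha(P)\in\Z$ for every divisor $P$ of $k^H$.
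\end{lem}

\begin{proof}
\setcounter{step}{0}
\begin{step}
We express $N\alpha(P)$ modulo $\Z$ as a character.

Take $Q$ and $e$ as in (\ref{ram}). The inertia group of $Q$ in $H$ is cyclic
of order $e$. Choose $\gamma\in\Gamma$ mapping to a generator and a
uniformizer $z\in k$ at $Q$ such that $\gamma(z)=\exp(2\pi i/e)z$.
Write $N\alpha(Q)=a/b$ with $a,b\in\Z$ and $b>0$. Set
$$w:=z^{1/b},\qquad k':=k(w),\qquad K':=K(w),\qquad\eta':=w^{-a}\eta.$$
Since $k$ is algebraically closed in $K$, we have $[K':K]=b$.
Let $Q'$ be the unique divisor of $k'$ over $Q$.
Its residue field is $\kappa:=\C(Q)$, and $w$ is a uniformizer.
Extend $\gamma$ to $K'$ by $\gamma(w)=\exp(2\pi i/be)w$.
Then $\gamma$ fixes $Q'$ and acts trivially on $\kappa$. By (\ref{ram}),
$$\gamma(\eta')=\lambda\eta',\qquad\lambda:=\exp(-2\pi iN\alpha(P)).$$
We have to prove $\lambda^{N_1/N}=1$.

Under a finite extension, the log discrepancy of a form is multiplied by the
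ramification index. Hence the minimum of $a(E,\eta)/\ord_E(w)$ over the
divisors $E$ of $K'$ over $Q'$ is $b\,\alpha(Q)=a/N$. This means
\begin{equation}\label{minzero}
\min_{E\text{ over }Q'}\frac{a(E,\eta')}{\ord_E(w)}=0.
\end{equation}
\end{step}

\begin{step}
We construct a dlt pair defined by $\eta'$.

Let $Z'$ be a smooth affine variety with function field $k'$ on which
$\dv(w)=Q'$. We freely shrink $Z'$ around the generic point of $Q'$.
Take a projective morphism $g:Y\to Z'$ from a smooth variety with function
field $K'$, such that the generic fiber maps to $F\otimes_kk'$ and
$\Supp\dv(\eta')\cup g^{-1}(Q')$ is a simple normal crossing divisor.
We may assume that every vertical component of this divisor dominates $Q'$.
Let $\Theta$ be the sum of $(g^*Q')_{\rm red}$ and the positive horizontal
part of $\Delta(\eta',Y)$. Then $\Theta\in\Phi_N$, and by (\ref{minzero}),
$$K_Y+\Theta\sim_{\Q}\Sigma:=\Theta-\Delta(\eta',Y)\geq0.$$

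On the generic fiber, $\Sigma$ is exceptional over $F\otimes_kk'$.
By \cite{BCHM}, the klt pair $(Y,\Theta-\epsilon g^*Q')$ thus has a good
minimal model over a dense open subset of $Z'$.
By \cite[Theorem~1.1]{HX}, it has one over $Z'$, and an MMP with scaling
reaches such a model \cite[Theorem~4.1]{Bir12}.
Since $g^*Q'\sim0$, this is also a $(K_Y+\Theta)$-MMP.
Replace $Y$ by its end result.

Now $(Y,\Theta)$ is dlt and $\Sigma$ is $g$-semi-ample.
The divisor $\Sigma$ has Iitaka dimension zero on the generic fiber, so it is
vertical. It is $g$-nef and supported over $Q'$, so $\Sigma=c\,g^*Q'$ for
some $c\geq0$. Thus
$$a(E,\eta')=a(E;Y,\Theta)+c\ord_E(w).$$
By (\ref{minzero}), we get $c=0$, that is, $\Theta=\Delta(\eta',Y)$.
After shrinking $Z'$, every lc center of $(Y,\Theta)$ maps onto $Q'$.

We may assume that the generic fibers of all the lc centers over $Q'$ are
geometrically irreducible. Indeed, this holds after some finite extension
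$\kappa'/\kappa$. Let $R:=\MO_{Z',Q'}$. The ring of invariants $R^\gamma$ has
residue field $\kappa$. Lift the minimal polynomial of a primitive element of
$\kappa'/\kappa$ to a monic polynomial $h\in R^\gamma[x]$.
Then $R[x]/(h)$ is a discrete valuation ring, \'etale over $R$, with residue
field $\kappa'$. We make this base change and extend $\gamma$ by
$\gamma(x)=x$. The pair stays dlt, and $\gamma$ still acts trivially on the
residue field.
\end{step}

\begin{step}
We realize $\lambda$ on a minimal lc center.

By a {\em flag} we mean a sequence
$$(K_0,\theta_0)=(K',\eta'),\qquad
(K_{j+1},\theta_{j+1})=(\C(E_j),\theta_j|_{E_j}),$$
where $E_j$ is a divisor of $K_j$ with $a(E_j,\theta_j)=0$, the divisor $E_0$
lies over $Q'$, and $\ord_{E_j}$ is trivial on $\kappa$ for $j\geq1$.
For $j\geq1$, the term $(K_j,\theta_j)$ is $\kappa$-isomorphic to
$$(\C(T_j)(t_1,\dots,t_r),\ (\eta'|_{T_j})\langle t\rangle)$$
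for some lc center $T_j$ of $(Y,\Theta)$ and some $r\geq0$.
This follows by induction from Lemma~\ref{toroidal}, applied first to $Y$ and
then to the dlt pair on $T_j\times(\PP^1)^r$, which is proper over $Q'$.
The flag cannot be prolonged if and only if $r=0$ and $T_j$ is minimal.

Let $T$ be a minimal lc center. A chain of lc centers gives a maximal flag
which ends with $(\C(T),\eta'|_T)$. Its image under $\gamma$ is again a
maximal flag. Hence there are a minimal lc center $T'$ and a
$\kappa$-isomorphism $\C(T)\simeq\C(T')$ which takes $\eta'|_T$ to
$\lambda\,\eta'|_{T'}$.
By Theorem~\ref{link}(2), we obtain a $\kappa$-automorphism of $\C(T)$ which
multiplies $\eta'|_T$ by $\lambda$.

This automorphism induces a crepant birational self-map of the geometric
generic fiber of $T\to Q'$. The pair on this fiber is irreducible and klt,
and its coefficients lie in $\frac1N\Z$.
Theorem~\ref{input}(3) gives $\lambda^{N_1/N}=1$.
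\qedhere
\end{step}
\end{proof}

\begin{thm}\label{klt}
There is a positive multiple $n=n(d,I)$ of $N$ with the following property.
Every klt Calabi--Yau field $K$ of dimension at most $d$ has a
$\Gamma_K$-invariant lc form of degree $-n$ which satisfies all the
conditions on $K$.
\end{thm}

\begin{proof}
We use Notation~\ref{nota-klt} and Lemma~\ref{eta}.
It is enough to find an invariant lc element of $H_n(W,B_W)=H_n(V,B)$.
If $\dim Z=0$, then $\eta^{-n/N}$ is one. Assume $\dim Z>0$.

Fix a non-zero rational top differential form $\sigma$ on $Z_0$, and use it
to define the canonical divisors on all varieties with function field $k^H$
or $k$. Define b-divisors on $Z_0$, and likewise on $Z$, by the coefficients
$$\mathbf B(P):=1-\alpha(P)-\ord_P(L),\qquad
\mathbf M(P):=\alpha(P)-1-\ord_P(\sigma).$$
Their traces $B_0$ and $M_0$ on $Z_0$ satisfy $K_{Z_0}+B_0+M_0=-L$.

\setcounter{step}{0}
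\begin{step}
We show that the b-divisor $\mathbf M$ on $Z_0$ is b-nef and that
$N_1\mathbf M$ is b-Cartier.

On $Z$, the b-divisors $\mathbf B$ and $\mathbf M$ are the discriminant and
the moduli part of the klt-trivial fibration $f:(W,B_W)\to Z$.
By \cite[Theorem~0.2]{Amb04}, the moduli part descends to a nef $\Q$-Cartier
divisor on some normal projective birational model $\widetilde Z\to Z$.
We may assume that $H$ acts on $\widetilde Z$.
By (\ref{ram}) and the Hurwitz formula, we have
$\mathbf M(Q)=e\,\mathbf M(P)$ whenever $Q$ lies over $P$.
Hence the trace of $\mathbf M$ on $\widetilde Z/H$ pulls back to the trace on
$\widetilde Z$. So it is $\Q$-Cartier and nef, and the same equality shows
that $\mathbf M$ descends to it.
On a resolution of $\widetilde Z/H$, the trace of $N_1\mathbf M$ is integral
by Lemma~\ref{denominator}, hence Cartier.

Thus $(Z_0,B_0+M_0)$ has generalized log discrepancies
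$\alpha(P)+\ord_P(L)>0$.
\end{step}

\begin{step}
We show $B_0\in\Phi_{N_1}$.

Let $P$ be a prime divisor on $Z_0$, and take a prime divisor $E$ on $W$ over
$P$. Write $a(E;W,B_W)=r/l$ with $r\in\frac1I\Z\cap(0,1]$ and $l\in\Z_{>0}$.
The number $c:=a(E,\eta)-\mu_E\alpha(P)$ is non-negative and lies in
$\frac1{N_1}\Z$. By Lemma~\ref{eta},
$$0<1-\mathbf B(P)=\frac{r-lc}{l\mu_E}.$$
The numerator lies in $\frac1{N_1}\Z\cap(0,1]$, as required.
\end{step}

\begin{step}
We construct the form.

By Theorem~\ref{birkar}, there are a multiple $n$ of $N$ depending only on
$d$ and $N_1$, a $\Q$-divisor $D\geq0$ on $Z_0$ and a function
$\psi\in k^H$ such that
$$nD=nL+\dv(\psi),\qquad\alpha(P)+\ord_P(L)-\ord_P(D)\geq0$$
for all divisors $P$ of $k^H$.
The form $s:=\psi\,\eta^{-n/N}$ is $\Gamma$-invariant, and
$$a(E,s)=a(E,\eta)+\ord_E(f_0^*(L-D))=a(E;W,B_W)-\ord_E(f_0^*D).$$
The last expression shows $s\in H_n(W,B_W)$. It also shows $a(E,s)>0$ if
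$\ord_E$ is trivial on $k^H$.
Any other $E$ lies over a divisor $P$ of $k^H$, and the middle expression
gives
$$a(E,s)\geq\mu_E\big(\alpha(P)+\ord_P(L)-\ord_P(D)\big)\geq0.$$
Hence $s$ is lc.
\qedhere
\end{step}
\end{proof}

\section{Boundedness of complements for slc pairs}

In this section, $n=n(d,I)$ is the integer given by Theorem~\ref{klt}.

\begin{dfn}\label{system}
A set $\MC$ of isomorphism classes of Calabi--Yau fields is {\em closed} if
$K\in\MC$ implies $K_E\in\MC$ for every lc divisor $E$ of $K$.
A {\em compatible system} on a closed set $\MC$ assigns to each $K\in\MC$ an
lc form $s_K$ of degree $-n$, subject to two requirements.
\begin{enumerate}
\item Every isomorphism $K\simeq K'$ takes $s_K$ to $s_{K'}$.
\item For every lc divisor $E$ of $K$, we have $a(E,s_K)=0$ and
$s_K|_E=s_{K_E}$.
\end{enumerate}
\end{dfn}

A Calabi--Yau field usually has infinitely many lc divisors.
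By the next lemma, (2) can be checked on a single dlt model.

\begin{lem}\label{one-model}
Let $V$ be a dlt model of a Calabi--Yau field $K$.
Suppose that a compatible system is given on a closed set which contains
$K_E$ for every lc divisor $E$ of $K$.
Let $s\in H_n(V,\rd{\Delta_V})$. If $s|_E=s_{K_E}$ holds for every component
$E$ of $\rd{\Delta_V}$, then it holds for every lc divisor $E$.
\end{lem}

\begin{proof}
Let $T$ be the center of $E$ on $V$, and set $K_T:=(\C(T),\omega|_T)$.
Taking residues along a chain of strata, we get $s|_T=s_{K_T}$.
By Lemma~\ref{toroidal},
$$K_E=(\C(T)(t),(\omega|_T)\langle t\rangle),\qquad
s|_E=s_{K_T}\langle t\rangle.$$
The substitutions $t_j\mapsto c_jt_j$ with $c_j\in\C^\times$ are
automorphisms of $K_E$. They fix $s_{K_E}$ by Definition~\ref{system}(1).
Hence $s_{K_E}=s'\langle t\rangle$ for a form $s'$ on $\C(T)$.
Take the residues along $t_r=0,\dots,t_1=0$ in turn.
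Definition~\ref{system}(2) gives $s'=s_{K_T}$.
\end{proof}

The next lemma allows us to average over $\Gamma_K$.
Invariant integrals are the classical tool for bounding pluricanonical
representations (cf.\ \cite{FG}).
Here the natural measure has infinite mass, so we first construct an
invariant weight.

\begin{lem}\label{average}
Let $V$ be a dlt model of a Calabi--Yau field $K$, and let
$U\subset H_n(V,\rd{\Delta_V})$ be a $\Gamma_K$-stable subspace. Set
$$U_0:=\{s\in U\mid s|_E=0\text{ for every lc divisor }E\}.$$
Then every $\Gamma_K$-stable coset of $U_0$ in $U$ contains a
$\Gamma_K$-invariant element.
\end{lem}

\begin{proof}
We may assume $U_0\neq0$. On a dense open subset of $V$, consider the measure
$\mu:=|\omega|^{2/m}$ and the functions $|s|:=|s^m\omega^n|^{1/m}$ for
$s\in U$. The group $\Gamma_K$ preserves $\mu$, and the assignment
$s\mapsto|s|$ is equivariant.

Take a log resolution $Y\to V$ and a norm on $U$. Choose local coordinates on
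$Y$ in which the exceptional divisors are coordinate hyperplanes and
$\Delta(\omega,Y)=\sum\delta_j\{x_j=0\}$. Locally, the density of $\mu$ is
comparable to $\prod|x_j|^{-2\delta_j}$.
Every $s\in U$ vanishes to order at least $n$ along the lc divisors, by
Lemma~\ref{toroidal}. Hence there are constants $C$ and $c$ such that
$$|s|\leq C\|s\|\prod_{\delta_j<1}|x_j|^{-c},\qquad
|v|\leq C\|v\|\prod_{\delta_j=1}|x_j|\prod_{\delta_j<1}|x_j|^{-c}$$
for $s\in U$ and $v\in U_0$.
Thus, for a small $\epsilon>0$, all the functions $|v|^\epsilon$ and
$|s|^\epsilon|v|^\epsilon$ are $\mu$-integrable.

The function $v\mapsto\int|v|^\epsilon d\mu$ on $U_0$ is continuous,
invariant, homogeneous of degree $\epsilon$ and positive outside the origin.
So the image of $\Gamma_K$ in $\mathrm{GL}(U_0)$ is relatively compact, and
it preserves a Hermitian inner product. Let $v_1,\dots,v_q$ be an orthonormal
basis. Then $\rho:=(\sum|v_j|^2)^{\epsilon/2}$ is an invariant function.

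The same argument, applied to $s\mapsto\int|s|^\epsilon\rho\,d\mu$, shows
that the image of $\Gamma_K$ in $\mathrm{GL}(U)$ has compact closure.
This compact group preserves the given coset. The average of any element of
the coset with respect to the Haar measure is the desired element.
\end{proof}

We can now construct compatible systems with prescribed vanishing.

\begin{prop}\label{key}
Let $\MC$ be a finite closed set of Calabi--Yau fields of dimension at most
$d$. Suppose that finitely many conditions on members of $\MC$ are given.
Then there is a compatible system on $\MC$ which satisfies them.
\end{prop}

\begin{proof}
We use induction on the largest dimension $j$ of a member of $\MC$, the case
$\MC=\emptyset$ being trivial.
The members of dimension less than $j$ form a closed set $\MC'$.
Choose a representative of each class of dimension $j$, and transport the
given conditions to it.
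For each representative $K$, we need a $\Gamma_K$-invariant lc form $s_K$
which satisfies these conditions and Definition~\ref{system}(2).
If $K$ is klt, Theorem~\ref{klt} provides it.
In the steps below, $K$ runs over the representatives which are not klt.

\setcounter{step}{0}
\begin{step}
We pass conditions down to $\MC'$.

By Lemma~\ref{mmp}(1), we may assume that there is one condition $(V_1,B_1)$
on $K$, where $V_1$ is a dlt model and $\rd{B_1}=\rd{\Delta_{V_1}}$. Set
$$U:=\bigcap_{\gamma\in\Gamma_K}\gamma\big(H_n(V_1,B_1)\big).$$
These spaces have finite dimension, so finitely many $\gamma$ suffice to cut
out $U$. Each $\gamma(H_n(V_1,B_1))$ is the space attached to a condition on
$K$. By Lemma~\ref{mmp}, there is a condition $(V,B)$ which satisfies the
assumptions of Proposition~\ref{extension} and
$$H_n(V,B)\subset U.$$
For each component $S_i$ of $\rd B$, we add the condition
$(S_i,\Diff_{S_i}(B-S_i))$ on $K_{S_i}\in\MC'$.

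Having done this for every $K$, we still have finitely many conditions on
$\MC'$. By induction, there is a compatible system on $\MC'$ which satisfies
them all. We fix one.
\end{step}

\begin{step}
We pass sections up to $K$.

By Definition~\ref{system}, the forms $s_{K_{S_i}}$ satisfy (a) and (b) of
Proposition~\ref{extension}. Hence they are the residues of some
$s\in H_n(V,B)\subset U$. By Lemma~\ref{one-model}, $s$ belongs to
$$\mathcal A:=\{s'\in U\mid s'|_E=s_{K_E}\text{ for every lc divisor }E\}.$$
Thus $\mathcal A$ is a coset of the subspace $U_0$ of Lemma~\ref{average}.
An element $\gamma\in\Gamma_K$ permutes the lc divisors and induces
isomorphisms $K_E\simeq K_{\gamma(E)}$. So $\mathcal A$ is $\Gamma_K$-stable
by Definition~\ref{system}(1).

By Lemma~\ref{average}, $\mathcal A$ contains an invariant element $s_K$.
It satisfies $(V_1,B_1)$, and it is lc by Lemma~\ref{lc-criterion} applied to
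$V_1$.
\qedhere
\end{step}
\end{proof}

The following theorem contains Theorem~\ref{intro-main}.

\begin{thm}\label{main}
Let $(X,\Delta)$ be a projective slc pair of dimension $d$ with
$K_X+\Delta\sim_{\Q}0$. Let $B\leq\Delta$ with $B\in\Phi_I$.
Then $(X,B)$ has an $n$-complement $B^+$ with the following properties.
\begin{enumerate}
\item Every lc place of $(X,\Delta)$ is an lc place of $(X,B^+)$.
\item If $X$ is connected, then every automorphism of $(X,\Delta)$ preserves
$B^+$.
\item If $X$ is normal and connected, then every crepant birational self-map
of $(X,\Delta)$ is crepant for $(X,B^+)$.
\end{enumerate}
\end{thm}

\begin{proof}
Take an even $m>0$ and a nowhere vanishing section $\omega$ of the invertible
sheaf $\MO_X(m(K_X+\Delta))$.
In (2) and (3), the group in question acts on $\C\omega$ by a character.
A subgroup of finite index preserves a component of the normalization, so the
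character has finite image by Theorem~\ref{finite}.
Replacing $\omega$ by a power, we may assume that the group fixes $\omega$.

Let $\coprod X_i\to X$ be the normalization. Let $D_i\subset X_i$ be the
conductor, and let $B_i$ be the strict transform of $B$.
Then $K_i:=(\C(X_i),\omega)$ is a Calabi--Yau field, and $(X_i,B_i+D_i)$ is a
condition on it.
By Lemma~\ref{toroidal} and induction on the dimension, the $K_i$ lie in a
finite closed set $\MC$. Proposition~\ref{key} gives a compatible system on
$\MC$ which satisfies these conditions.
The forms $s_{K_i}^{-1}$ define a rational section $\theta$ of
$\omega_X^{[n]}$.

Let $x$ be a generic point of the non-normal locus of $X$.
The conductor is a double cover of $x$. Let $\tau$ be its involution.
By \cite[Proposition~5.8]{Kol13}, a form of even degree $l>0$ with poles of
order at most $l$ along the conductor is a section of $\omega_X^{\otimes l}$
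at $x$ if and only if its residue is $\tau$-invariant.
This applies to $\omega$. Hence $\tau$ gives an isomorphism
$K_E\simeq K_{\tau(E)}$ for each component $E$ of the conductor over $x$.
By Definition~\ref{system}, $\theta$ has a pole of order exactly $n$ along
$E$, and its residue is $\tau$-invariant.
Therefore $\theta$ generates $\omega_X^{\otimes n}$ at $x$.

Set $B^+:=-\frac1n\dv(\theta)$. No component of $B^+$ lies in the non-normal
locus, and $B^+\geq B$. Since $X$ is $S_2$, the section $\theta$ gives an
isomorphism $\MO_X\simeq\MO_X(n(K_X+B^+))$.
Each $s_{K_i}$ is lc, so $(X,B^+)$ is slc.
Finally, (1) follows from Definition~\ref{system}(2), while (2) and (3)
follow from Definition~\ref{system}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro-fano}]
Take $l\geq2$ such that $|-l(K_X+B)|$ is free, and let $G$ be a general
member. By Bertini's theorem on a log resolution of the normalization,
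$(X,B+\frac1lG)$ is slc. Apply Theorem~\ref{main} with $\Delta:=B+\frac1lG$.
\end{proof}

\begin{rem}\label{lowdim}
If $X$ is connected and not normal, then no $K_i$ is klt.
So Theorem~\ref{input}(3) is used only in dimension at most $d-1$.
For $d\leq3$, the required cases of Theorem~\ref{input} then follow from the
minimal model program and abundance for threefolds \cite{KMM}, the global ACC
\cite{HMX}, and \cite[Theorem~1.4 and Corollary~1.6]{JL}.
\end{rem}

\section{Appendix: Coefficients, lc divisors and dlt models}

We prove three standard facts in the form in which they were used above.
For the first one, compare \cite[Section~3]{PS}.

\begin{lem}\label{coeff}
\begin{enumerate}
\item If $b\in\Phi_I$ and $I$ divides $n$, then $\rd{(n+1)b}\geq nb$.
\item If $(V,B)$ is dlt, $B\in\Phi_I$ and $S$ is a component of $\rd B$, then
$\Diff_S(B-S)\in\Phi_I$.
\end{enumerate}
\end{lem}

\begin{proof}
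Set $R:=\frac1I\Z\cap[0,1]$.

(1) Write $b=1-r/l$ with $r\in R$. Then $nb\in\frac1l\Z$, so
$\lceil nb\rceil-nb\leq1-1/l\leq b$. Hence $(n+1)b\geq\lceil nb\rceil$.

(2) By \cite[Corollary~3.10]{Sho92}, a coefficient of the different is
$1-(1-\sum b_j)/l$, where $l\in\Z_{>0}$, the $b_j$ are coefficients of $B$
(possibly repeated), and $\sum b_j\leq1$.
Write $b_j=1-r_j/l_j$ with $r_j\in R$.
If two of the $l_j$ are at least $2$, then $\sum b_j=1$.
If all of them equal $1$, then $1-\sum b_j\in R$.
Otherwise we may assume that $l_j=1$ for $j>1$, and then
$$1-\sum b_j=\frac{r_1-l_1\sum_{j>1}b_j}{l_1},$$
where the numerator lies in $R$. In each case the coefficient is in $\Phi_I$.
\end{proof}

\begin{lem}\label{toroidal}
Let $(V,\Delta)$ be a dlt pair. Let $E$ be a divisor with $a(E;V,\Delta)=0$
whose center $T$ on $V$ has codimension $r+1$.
Then $\C(E)=\C(T)(t_1,\dots,t_r)$ for suitable $t_j$ with the following
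property. If $\theta$ is a form of degree $l$ and
$\dv(\theta)+l\rd\Delta\geq0$ at the generic point of $T$, then
$\ord_E(\theta)\geq-l$ and $\theta|_E=(\theta|_T)\langle t\rangle$.

In particular, for a Calabi--Yau field $K$, the $K_E$ are Calabi--Yau fields,
and they fall into finitely many isomorphism classes.
\end{lem}

\begin{proof}
At the generic point of $T$, the variety $V$ is smooth and
$\Delta=\{x_0\cdots x_r=0\}$ in suitable coordinates $(x,y)$.
We reach $E$ by repeatedly blowing up its center, and each of these centers
is a stratum. Hence $\ord_E$ is a monomial valuation in $x_0,\dots,x_r$.
Choose a basis $x',t_1,\dots,t_r$ of the group of Laurent monomials in the
$x_j$ such that $\ord_E(x')=1$ and $\ord_E(t_j)=0$.
Then $\C(E)=\C(T)(t)$ and
$$\frac{dx_0}{x_0}\wedge\cdots\wedge\frac{dx_r}{x_r}
=\pm\frac{dx'}{x'}\wedge\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_r}{t_r}.$$
We can write
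$\theta=u\,(\frac{dx_0}{x_0}\wedge\cdots\wedge\frac{dx_r}{x_r}\wedge dy)^{\otimes l}$
with $u$ regular at the generic point of $T$. Since $u|_E=u|_T$, the formula
follows.

For the last assertion, take a dlt model $V$ of $K$. It has finitely many lc
centers $T$, and $T\times(\PP^1)^r$ is a model of $K_E$ by adjunction.
\end{proof}

The minimal model program in (2) below is the one used in \cite{FMX}.

\begin{lem}\label{mmp}
Let $K$ be a Calabi--Yau field.
\begin{enumerate}
\item Given conditions $(V_1,B_1),\dots,(V_q,B_q)$, there is a condition
$(V,B)$ such that $V$ is a dlt model, $\rd B=\rd{\Delta_V}$, and
$H_n(V,B)\subset\bigcap_jH_n(V_j,B_j)$ for all $n$.
\item Let $(V,B)$ be a condition such that $V$ is a dlt model and
$\rd B=\rd{\Delta_V}$. Then there is a birational contraction
$V\dashrightarrow W$ to a dlt model such that $\Delta_W-B_W$ is semi-ample
and $H_n(W,B_W)=H_n(V,B)$ for all $n$. Here $B_W$ is the push-forward of $B$.
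\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a log resolution $Y$ of $(V_1,\Delta_{V_1})$ which dominates all the
$V_j$. Define a boundary $\Theta$ on $Y$ as follows. The coefficient of $E$
is $1-a(E,\omega)$ if $E$ is a divisor on some $V_j$, and it is $1$
otherwise. Then $K_Y+\Theta\sim_{\Q}\sum a(E,\omega)E$, where the sum is over
the divisors of the second kind. This sum is effective and exceptional over
$V_1$. By \cite[Theorem~3.4]{Bir12}, a $(K_Y+\Theta)$-MMP over $V_1$
contracts exactly its components.
We obtain a dlt model $V$ which contains every prime divisor of every $V_j$.
Let $B$ have coefficient $1$ along $\rd{\Delta_V}$. Along any other prime
divisor, let it have the largest of the coefficients in the $B_j$, or zero if
the divisor lies on no $V_j$.

(2) The divisor $G:=\Delta_V-B$ contains no lc center of $(V,\Delta_V)$.
So $(V,\Delta_V+\epsilon G)$ is dlt for small rational $\epsilon>0$, and
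$K_V+\Delta_V+\epsilon G\sim_{\Q}\epsilon G\geq 0$.
By Theorem~\ref{input}(1) and \cite[Theorem~4.1]{Bir12}, an MMP with scaling
ends with a good minimal model $W$. It is a dlt model, and
$G_W=\Delta_W-B_W$ is semi-ample.

The inclusion $H_n(V,B)\subset H_n(W,B_W)$ is clear.
On a common resolution, the pull-back of $G$ is at least that of $G_W$.
Hence $a(E;W,B_W)\leq a(E;V,B)$ for all $E$.
If $0\neq s\in H_n(W,B_W)$, then $a(E,s)\leq a(E;W,B_W)$ for all $E$.
Applying both inequalities to the prime divisors on $V$, we get
$s\in H_n(V,B)$.
\end{proof}

\end{document}
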